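\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=28mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Nm}{\mathbf N}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\re}{\operatorname{re}}
\newcommand{\lle}{\preccurlyeq}
\newcommand{\mf}{\mathfrak}
\newcommand{\HH}{\mathcal H}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}

\title[Twists of arbitrary conductor on $\GL_3$]{Subconvexity on $\GL_3$ over number fields:\\ twists of arbitrary conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
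\begin{abstract}
Fix a unitary cuspidal automorphic representation $\pi$ of $\GL_3$ over a number field. We prove that
\[L(\pi\otimes\chi,\tfrac12)\ll \Nm(\mf q)^{3/4-1/10+\epsilon}\]
for all finite order Hecke characters $\chi$, with no restriction on the conductor $\mf q$.
\end{abstract}
\maketitle

\section{Introduction}

Let $\pi$ be a cuspidal automorphic representation of $\GL_3$ over a number field $F$, and let $\chi$ be a Hecke character of conductor $\mf q$. A subconvex bound in the twist aspect is an estimate
\begin{equation}\label{sub}
L(\pi\otimes\chi,\tfrac12)\ll\Nm(\mf q)^{3/4-\kappa_0+\epsilon},\qquad\kappa_0>0 .
\end{equation}
Over $\mathbb Q$, Blomer \cite{Bl} obtained $\kappa_0=1/8$ for self-dual $\pi$ and quadratic $\chi$ of prime conductor. His method uses the non-negativity of central values. For general $\pi$ and prime conductor the first bound is due to Munshi \cite{Mu}. Holowinsky and Nelson \cite{HoN} reached $\kappa_0=1/36$, and Sharma \cite{Sh} reached $1/32$. The value $3/40$ is known for some special moduli: powers of a fixed prime (Sun and Zhao \cite{SZ}), and moduli $q$ with a prime factor of size $q^{2/5+o(1)}$ (Lin and Michel \cite{LM}).

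Over an arbitrary number field, Berta \cite{Be} proved \eqref{sub} with $\kappa_0=1/36$ for prime $\mf q$, assuming that the conductor of $\pi$ is coprime to the discriminant of $F$. Schumacher \cite{Sc} obtained the same exponent in a bound that is also uniform in the $t$-aspect. We increase the saving and remove both assumptions.

\begin{theorem}\label{main}
Let $F$ be a number field and $\pi$ a unitary cuspidal automorphic representation of $\GL_3/F$. For every unitary Hecke character $\chi$ of $F$, of any conductor $\mf q$,
\[L(\pi\otimes\chi,\tfrac12)\ll_{F,\pi,\chi_\infty,\epsilon}\Nm(\mf q)^{13/20+\epsilon}.\]
In particular, \eqref{sub} holds with $\kappa_0=1/10$, uniformly over all $\chi$ of finite order.
\end{theorem}

\begin{remark}
The ideal $\mf q$ may share factors with the conductor of $\pi$ and with the discriminant. The Ramanujan conjecture is not assumed.
\end{remark}

\begin{remark}
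We do not reach the saving $1/8$ of \cite{Bl}. The main loss occurs in H\"older's inequality in Section \ref{sec:reg}, where only a sixth moment is available to us. We also do not track the dependence on $F$, $\pi$ or $\chi_\infty$.
\end{remark}

\subsection{Strategy for the proof and structure of the paper}
Put $q=\Nm(\mf q)$. As in \cite{Sh}, we view the square of the $L$-value as a $\GL_3\times\GL_2$ value with an Eisenstein series on $\GL_2$. We amplify the corresponding period, in the sense of \cite{DFI}, by primes of norm about $L$. The Cauchy--Schwarz inequality then gives roughly
\[|L(\pi\otimes\chi,\tfrac12)|^2\ll q^{3/2}L^{-2}\|\Psi\|\]
for a Poincar\'e series $\Psi$. The square $\|\Psi\|^2$ is the geometric side of a relative trace formula for $\GL_2\backslash\GL_3/\GL_2$. Amplified formulas of this kind were used for subconvexity by Nelson \cite{Ne}, Marshall \cite{Ma}, Hu and Nelson \cite{HuN} and Yang \cite{Ya}. Our analysis at prime powers uses the microlocal viewpoint of \cite{NV,HuN}.

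The diagonal contributes $L^3$ to $\|\Psi\|^2$. Each regular term involves a local operator at $\mf q$, which we show has size $q^{-1}$ in mean square. It also involves an integral over a split torus, whose spectral expansion produces four Hecke $L$-functions. We separate these from the amplifier by H\"older's inequality, and bound the two factors by the large sieve and by Parseval's identity. The result is $L^{14/3}q^{-2/3}$, which equals $L^3$ for $L=q^{2/5}$.

The paper is organized as follows.
\begin{itemize}
\item Sections \ref{sec:not} and \ref{sec:count} contain the notation, a counting lemma and the sixth moment.
\item Section \ref{sec:loc} proves the local estimates.
\item Section \ref{sec:eis} treats the Eisenstein series and its toric periods.
\item Sections \ref{sec:afe} and \ref{sec:amp} reduce Theorem \ref{main} to a bound for $\|\Psi\|$.
\item Sections \ref{sec:sing} and \ref{sec:reg} prove that bound.
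\end{itemize}

\section{Notation and basic set-up}\label{sec:not}

Let $\A$ be the ad\`ele ring of $F$, $\psi$ its standard character and $S_\infty$ the set of archimedean places. Absolute values, and norms $\|\cdot\|_v$ of vectors, are normalized as in the product formula. At a finite place $v$ we write $O,\mf p,\varpi$ and $p=\Nm\mf p$ for the integers, the maximal ideal, a uniformizer and the residue cardinality. The analytic conductor of a character of $F_v^\times$ is $C(\nu_v)$.

Let $S_0$ be the set of finite places dividing $6$, the discriminant or the conductor of $\pi$, and let $S=S_0\cup\{v\mid\mf q\}$. We assume that $q=\Nm\mf q$ is large, and we put
\[L=q^{2/5}.\]

\subsection{Asymptotic notation}
Constants may depend on $F,\pi,\chi_\infty$, hence on the places in $S_0$. We write $A\lle B$ if $A\ll_\epsilon q^\epsilon B$ for every $\epsilon>0$. Factors $O(1)^{|S|}$ and divisor functions are $\lle1$. So is the number of ideals of norm $q^{O(1)}$ supported on $S$.

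We often use the following fact. A translate of an ad\`elic box with radii $R_v$ contains $O(1+\prod R_v)$ elements of $F$. If the box is centred at $0$, it contains $O(\prod R_v)$ non-zero elements.

\subsection{Special elements}
Let $G=\GL_3$, with centre $Z$. Let $H=\GL_2$ be its upper left block, $B_H\subset H$ the upper triangular group, and $T=\{\diag(c,1)\}\subset H$. Let $e_1,e_2,e_3$ be the standard basis and $e_i^*$ the dual basis. Put $e=e_3$, $w=e_3^*$ and $z=ew$. The map $\gamma\mapsto z'=\gamma z\gamma^{-1}$ identifies $G/ZH$ with the set of rank one idempotents $z'=e'w'/w'(e')$. We set
\[t=t(z')=\tr(zz').\]
At a finite place let $K=G(O)$ and $K_H=H(O)$, both of volume one. Let $K(m)$ and $K_H(m)$ be their principal congruence subgroups modulo $\mf p^m$.

Whittaker functions are taken with respect to the \emph{ordering} $e_1,e_3,e_2$ and the character $\psi(u_{13}+u_{32})$. The centre of the unipotent group is then the root subgroup $u_{12}(\cdot)\subset H$. The opposite Borel subgroup $B^-$ is the stabilizer of the lines of $e_2$ and $e_1^*$. We put $n_1=1+e_1e_3^*+e_3e_2^*$.

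\subsection{Basic vectors}
Let $\omega$ be the central character of $\pi$ and $\lambda(\mf l)$ its Hecke eigenvalues. By \cite{LRS}, the Satake parameters are bounded by $p^\vartheta$ for some fixed $\vartheta<1/2$. The Kirillov model contains all smooth functions of compact support modulo the unipotent group; see \cite{Ja,Ke} for archimedean places. We may therefore fix vectors $\varphi_v^\circ\in\pi_v$, with Whittaker functions $W_v^\circ$, as follows.
\begin{itemize}
\item For finite $v\notin S_0$, $\varphi_v^\circ$ is spherical and $W^\circ_v(1)=1$. We put $c_v=0$.
\item For $v\in S_0$, the Kirillov function has compact support, and $W^\circ_v(\diag(y_1,y_2,1))$ is the indicator of $|y_1|=|y_2|^{-1}=\Nm\mf d_v$, where $\mf d$ is the different. We fix $c_v\ge1$ such that $K(c_v)$ fixes $\varphi^\circ_v$.
\item At infinity, $W_\infty^\circ(\diag(y_1,y_2,1))\chi_\infty(y_1y_2)|y_2/y_1|^{1/2}=\Phi(y_1)\Phi(1/y_2)$. Here $\Phi\in C_c^\infty(F_\infty^\times)$ is a non-negative product function of integral one.
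\end{itemize}
For $v\in S$ let $a_v$ be the conductor exponent of $\chi_v$. Put $d=d_v=\max(a_v,c_v)$ and $q_v=p^{d}$, so that $\prod q_v\asymp q$. We call $v\in S$ \emph{active} if $a_v\ge2c_v$. At the other places of $S$, $q_v$ is bounded.

\section{Counting points and characters}\label{sec:count}

For $x\in H(\A)$ and $y\in\PP^1(F)$ define the height $h(y;x)=|\det x|^{1/2}\prod_v\|x_v^{-1}y\|_v$.

\begin{lemma}\label{height}
Distinct points satisfy $h(y;x)h(y';x)\ge1$. The number of $y$ with $h(y;x)\le Y$ is $O(1+Y^2)$, uniformly in $x$. Its integral over $x\in H(F)\backslash H(\A)$ with $|\det x|\asymp1$ is $O(Y^2)$.
\end{lemma}

\begin{proof}
The first claim is the product formula for $\det(y,y')$, and the last follows by unfolding. For the second, rescale the lattice in $F_\infty^2$ defined by $x$ to have covolume one. By finiteness of the class group and the unit theorem, each line of height at most $Y$ contains a non-zero lattice vector in a fixed ball of volume $O(Y^2)$. If two lines occur, the lattice points in a comparable ball span $F_\infty^2$ over $\mathbb R$, so their number is $O(Y^2)$.
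\end{proof}

We write $d\nu$ for Plancherel measure on the group of unitary Hecke characters.

\begin{lemma}\label{sixth}
Let $C_v\ge1$ for $v\in S\cup S_\infty$, let $C=\prod C_v$ and $M\ge1$, and suppose $CM\le q^{O(1)}$. Let $\mathcal F$ be the set of $\nu$, not of the form $|\cdot|^{i\tau}$, such that $C(\nu_v)\le C_v$ on $S\cup S_\infty$ and the conductor $\mf f$ of $\nu$ away from $S$ has norm at most $M$. For $\frac12\le\sigma\le1$,
\[\int_{\mathcal F}|L^S(\nu,\sigma)|^6\,d\nu\lle CM^2+(CM)^{3/2}.\]
\end{lemma}

\begin{proof}
Apply the approximate functional equation \cite[Theorem 5.3]{IK}, remove the weight by Mellin inversion, and extract the part of each ideal supported on $S$. The cube of the resulting sum has length $\lle(CM)^{3/2}$. So it suffices to prove
\begin{equation}\label{sieve}
\int_{\mathcal F}\Big|\sum_{\mf a}\beta_{\mf a}\nu(\mf a)\Big|^2d\nu\lle(CM^2+A)\sum_{\mf a}|\beta_{\mf a}|^2 ,
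\end{equation}
where the ideals $\mf a$ are prime to $S$, lie in one class, and have norm $\asymp A$.

Let $c$ be a finite id\`ele, trivial at $S$, that generates one of them. Write $\mf a=(c\alpha)$ with $\alpha\in F^\times$ of size $\asymp1$ at each archimedean place. Expanding the primitive character $\nu_{\mf f}$ by Gauss sums gives
\[\nu(\mf a)=\varepsilon(\nu)\,\overline\nu_{S\cup S_\infty}(\alpha)\,\Nm\mf f^{-1/2}\sum_b\nu_{\mf f}(b)\psi(bc\alpha),\qquad|\varepsilon(\nu)|=1,\]
where $b$ runs over the generators of $\mf f^{-1}\widehat O/\widehat O$. The Hecke characters with given restriction to $\widehat O^\times$ and with $\nu_\infty$ in a given unit ball have measure $O(1)$. By Sobolev's inequality we may therefore integrate over all characters of $(O_F/\mf f)^\times\times\prod_SO_v^\times\times F_\infty^\times$ with $C(\nu_v)\ll C_v$, after multiplying $\beta_{\mf a}$ by bounded factors. Orthogonality and Gallagher's lemma \cite{Ga} bound the left side of \eqref{sieve} by
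\[\lle C^2\int\sum_{\mf f}\sum_b\Big|\sum_{|\alpha/y_v-1|_v\le1/C_v\ (v\in S\cup S_\infty)}\beta_{\mf a}\psi(bc\alpha)\Big|^2d^\times y,\]
with the archimedean radii shrunk by a constant.

For fixed $y$, the $\alpha$ lie in a translate of a box of volume $\asymp A/C$. By duality and Poisson summation, the large sieve constant is $\ll A/C$ times the maximum over $b$ of the number of $\xi\in F$ with
\[|\xi|_v\ll C_v\quad(v\in S\cup S_\infty),\qquad\prod_{v\notin S\cup S_\infty}\max(1,|\xi/c+b|_v)\le M .\]
By Lemma \ref{height}, applied to the points $(\xi:1)$, this number is $O(1+M^2C/A)$. Integrating over $y$ gives \eqref{sieve}.
\end{proof}

\section{Local test vectors and their correlations}\label{sec:loc}

Fix $v\in S$. In this section the symbol $\ll$ may absorb a factor $d^{O(1)}$. To $g\in K$ we attach the flag $(P,l)=(ge_2,e_1^*g^{-1})$. The group $B_H$ acts simply transitively on the flags with $P_2P_3l_1l_3$ invertible. Hence
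\[\Omega=O^\times B_H(O)\,n_1\,(B^-\cap K(c_v))\]
is invariant under $K(\max(c_v,1))$ and has volume $\gg1$. Let $\beta$ be the function supported on $\Omega$ given by $\omega^{-1}$ of the scalar factor. For $y=he_1$ with $h\in K_H$, put
\begin{equation}\label{u}
u_y(g)=\beta(h^{-1}g)\,\chi\!\left(\frac{\det(y,P,e)\,l(e)}{w(P)\,l(y)}\right).
\end{equation}
The four factors in the fraction are units on the support. For $v\notin S_0$ the factor $\beta(h^{-1}g)$ is the indicator of this condition. The group $K$ acts on $L^2(K/K(d))$ by left translation, and
\begin{equation}\label{equi}
hu_y=\overline\chi(\det h)u_{hy}\qquad(h\in K_H).
\end{equation}
Let $\HH_v=\ell^2(\PP^1(O/\mf p^d))$, and let $J$ send the basis vector at $y$ to $u_y$. A vector is \emph{old} if it is pulled back from $\PP^1(O/\mf p^{d-1})$. For $\gamma\in K$ put
\[U=U(\gamma)=J^*\gamma J.\]

By \eqref{equi}, $UU^*$ depends only on $z'=\gamma z\gamma^{-1}$. Choose primitive vectors
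\[e'=(\varpi^i\ba,r),\qquad w'=(\varpi^j\bb,s),\]
with $\ba,\bb$ primitive and $0\le i,j\le\infty$. Then $w'(e')$ is a unit. Put $n=\bb\ba$ and $\kappa=p^{i+j}$, so that $|t|=|rs|$ and $|1-t|=|n|/\kappa$. A \emph{family} is a set of $z'$ with $t\ne0,1$ obtained by fixing $i,j,\ba,\bb,|r|,|s|$. Conjugation by the centre of $K_H$ replaces $(r,s)$ by $(cr,s/c)$ and does not change $UU^*$. So on a family, $UU^*$ is a function of $t$.

\begin{proposition}\label{local}
\begin{enumerate}[\rm(i)]
\item We have $\|J\|\ll1$. If $v$ is active, $J$ kills the old vectors.
\item If $t=1$, then $\|U\|\ll\kappa q_v^{-1/2}$. If $i$ or $j$ is infinite, then $\|U\|\ll p^{2\min(i,j)}/q_v$.
\item For each family there are numbers $\varrho\ge1$ and $0<R\le|1-t|$, and positive operators $Q_{\mathcal C}$ indexed by the balls $\mathcal C$ of radius $R$, with the following properties. We have $UU^*\le Q_{\mathcal C}$ for $t\in\mathcal C$, we have $\varrho^2\le|t(1-t)|^{-1}$, and $Q=\sum Q_{\mathcal C}$ satisfies
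\[\max\Big(\frac R{|1-t|},q_v^{-4/5}\Big)\|Q\|\ll\frac{\varrho^2\kappa^2}{q_v^2},\qquad
\max(R,q_v^{-4/5})\tr Q\ll\frac{\kappa^2}{\varrho\,q_v}.\]
\end{enumerate}
\end{proposition}

If $\|U\|\ll\kappa/q_v$ on a family, then (iii) holds with $\varrho=1$, $R=|1-t|$ and a single ball. In particular, there is nothing to prove unless $v$ is active.

\subsection{The case $d=1$}
Here $v\notin S_0$. We work over the residue field and extend characters by zero. On the support of \eqref{u}, the linear forms $\det(y,P,e)$ and $l(y)$ in $y$ are independent, so $\sum_yu_y=0$. By \eqref{equi}, the product $\langle u_y,u_{y'}\rangle$ is constant for $y\ne y'$. This proves (i). Parts (ii) and (iii) follow from the next lemma. In its exceptional case we take $R=|t|\le p^{-2}$ and $\varrho=p^{1/10}$.

\begin{lemma}\label{finite}
Let $z'\ne z$ over the residue field. Then $\|U\|\ll1/p$ unless $r=s=0$. In that case $\|U\|^2\le\tr UU^*\ll1/p$.
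\end{lemma}

We use Deligne's theorem \cite{De} and two further facts.

(A) Consider a multiplicative convolution of $m$ functions $\alpha_i(x)(\beta_i\overline\alpha_i)(1-x)$; we say it has type $(\alpha_i;\beta_i)$. If no $\alpha_i$ equals a $\beta_j$, it is up to sign the trace function of a geometrically irreducible tame sheaf of rank $m$ and weight $m-1$ on $\PP^1\smallsetminus\{0,1,\infty\}$. The local monodromy has characters $\alpha_i$ at $0$ and is a pseudo-reflection at $1$. In general the weights are at most $m-1$, and the geometric constituents are Kummer sheaves or sheaves of this kind \cite[\S8.4]{Ka2}.

(B) Consider a product of multiplicative characters of cross-ratios of boundedly many points of $\PP^1$. Fix four of the points, with cross-ratio $t$, and sum over the others. For $t\ne0,1,\infty$ the result is the trace function of a virtual lisse tame sheaf of bounded total rank, mixed of integer weights. This is \cite[\S4.7]{Ka1} applied to the maps $M_{0,m}\to M_{0,4}$, which have relative normal crossings compactifications over $\mathbb Z$.

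\begin{proof}[Proof of Lemma \ref{finite}]
Up to a common factor of modulus one, the vectors $\gamma u_y$ are the functions $u'_{y'}$, $y'\in\PP(\ker w')$, defined by \eqref{u} with $e',w'$. Inner products are averages over $\asymp p^3$ flags.

\emph{Case 1: $t\ne1$.} Let $V_0=\langle e,e'\rangle$, with determinant $[\ ,\ ]$. Let $P_0,b,b'$ span $\ker w\cap\ker w'$, $V_0\cap\ker w$ and $V_0\cap\ker w'$. The torus scaling $P_0$ fixes $z$ and $z'$, and we decompose under it. For a character $\nu\ne1$ put $\theta=\sum_{y\ne0}\nu(y)u_{b+yP_0}$, and define $\theta'$ likewise. We need $\langle\theta,\theta'\rangle\ll1$. By Weil's bound $\theta\ll\sqrt p$ outside $O(p)$ flags, so we may discard any $O(p^2)$ flags.

We may thus assume that $\ker l$ is the graph of a non-zero linear form $\ell$ on $V_0$, with kernel $o$, and that $P=x+\ell(x)P_0$. Up to constants of modulus one,
\[u_b=\chi\Big(\frac{\ell(e)\ell(x)}{[x,b]\ell(b)}\Big),\qquad u_{P_0}=\chi\Big(\frac{\ell(e)[x,e]}{[x,b]}\Big),\qquad
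\theta=u_b\,\nu(\ell(b))\,f\Big(\frac{\ell(e)[x,b]}{\ell(x)[e,b]}\Big),\]
where $f(x)=\sum_{x_1x_2=x}\overline\nu(1-x_1)\chi(1-x_2)$ has type $(1,1;\overline\nu,\chi)$. For each $o$ use the coordinate on $\PP(V_0)$ with $(o,b,b')=(\infty,0,1)$, and put $c=1/e$ and $c'=1/(1-e')$. Then $t=(1-c)(1-c')$. For $t\ne0$ we obtain $\langle\theta,\theta'\rangle\ll1+p^{-2}|\mathcal M(t)|$, where
\[\mathcal M(t)=\sum_{(1-c)(1-c')=t}\chi(c/c')\,(\nu\overline\chi^3)(1-c)\sum_x\chi\Big(\frac{1-x}x\Big)f(cx)\overline{f(c'(1-x))}.\]
Put $f_\mu(x)=\sum_c\chi(c)\mu(1-c)f(cx)$, which has type $(1,1,\overline{\chi\mu};\overline\nu,\chi,\overline\chi)$. Then
\[\sum_{t\ne0}\mathcal M(t)\mu(t)=\sum_x\chi\Big(\frac{1-x}x\Big)f_{\mu\nu\overline\chi^3}(x)\overline{f_{\overline\mu}(1-x)}\ll p^3 .\]
For all but $O(1)$ characters $\mu$, both sheaves are irreducible of rank three, and the first, including its twist, has no invariants at $x=0$. The second has a pseudo-reflection there. The sum is then $O(p^{5/2})$. By Plancherel, $\sum_t|\mathcal M(t)|^2\ll p^5$.

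This holds with an absolute constant over every finite extension. By (B), $\mathcal M$ is the trace function of a virtual lisse sheaf on $t\neq0,1$. Suppose its highest non-vanishing weight is $w_0$. By quasi-orthogonality of irreducible sheaves, the second moment over the extension of degree $m$ is $\gg p^{m(w_0+1)}$ for infinitely many $m$. So $w_0\le4$, and $\mathcal M(t)\ll p^2$ for all $t\ne0,1$.

Suppose $t=0$. By symmetry let $e=b'$, so that $c=1$. If $e'\ne b$, then $\mathcal M(t)$ is replaced by
\[\sum_x\chi((1-x)/x)f(x)\overline{f_{\nu\overline\chi^3}(1-x)}.\]
The first sheaf is irreducible of rank two with no invariants at $0$. Every constituent of the second has rank one or has invariants there. So the sum is $O(p^2)$. If also $e'=b$, we are in the exceptional case. The $x$-sum is then $O(p^{3/2})$ for the same reason, and it does not depend on $o$. The $o$-sum is $O(1)$ unless $\nu=\chi^3$. This gives the stated bounds for $\nu\ne1$.

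It remains to pair $u_b,u_{P_0}$ with $u'_{b'},u'_{P_0}$. We need sums over $(o,x)$ of size $O(p)$, or $O(p^{3/2})$ in the exceptional case. For $(b,b')$ the $x$-sum is $O(1)$, and for $(P_0,P_0)$ the $o$-sum is $O(1)$. The two mixed pairs are symmetric, and one of them gives
\[\sum_{o,x}\chi\Big(\frac{[o,x][o,e][x,b']}{[o,b][o,e'][x,b][x,e']}\Big).\]
If $b\ne e'$, the $o$-sum is irreducible of rank two in $x$ by (A), and the total is $O(p)$. If $b=e'$, the total is a Jacobi sum in two variables. It is $O(p)$ if $e\ne b'$ and $O(p^{3/2})$ otherwise.

\emph{Case 2: $t=1$, $e\not\parallel e'$, $w\not\parallel w'$.} Choose coordinates with $e=(1,0,0)$, $e'=(1,0,1)$, $w=(1,0,0)$, $w'=(1,-1,0)$ and $P_0=(0,0,1)$. We decompose under the unipotent group fixing $z$ and $z'$. Up to $O(p^2)$ flags, $l=(-X,-Y,1)$ and $P=(x,1,Xx+Y)$. Then $u_{P_0}=\chi(X/x)$ and $u'_{P_0}=\chi((X-1)/(x-1))$ up to sign, and their inner product is $O(1/p)$.

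For a non-trivial additive character $\psi$ put $\theta=\sum_y\psi(y)u_{(0,1,y)}$ and $\theta'=\sum_y\psi(y)u'_{(1,1,y)}$. Both are $O(\sqrt p)$ everywhere. We find $\langle\theta,\theta'\rangle\ll1+p^{-2}|\mathcal M|$, where
\[\mathcal M=\sum_{X,x,y,y'}\chi\Big(\frac{X(x-1)(1-1/y)}{x(X-1)(1-1/y')}\Big)\psi(m),\qquad m=-X+yXx-y'(X-1)(x-1).\]
Replace the variable $X$ by $m$. The triples $(x,y,y')$ for which $m$ does not depend on $X$ contribute $O(p^2)$, both before and after. Thus $\mathcal M=\sum_m\psi(m)\mathcal K(m)+O(p^2)$, where $\mathcal K(0),\mathcal K(-1)\ll p^2$ and otherwise
\[\mathcal K(m)=\chi\Big(\frac m{m+1}\Big)\sum_x\chi\Big(\frac{x-1}x\Big)f_0\Big(\frac x{m+1}\Big)\overline{f_0\Big(\frac{x-1}m\Big)},\]
with $f_0$ of type $(1,1;\chi,\overline\chi)$. The first sheaf is ramified at $x=0$ and the second is not. So $\mathcal K$ has weights at most $3$. It is tame by (B), and therefore $\mathcal M\ll p^2$.

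\emph{Case 3: $e=e'$.} Write $w'=w-b$, where $b$ is a non-zero form on the quotient by $e$. Let $\ker l$ be the graph of a form $\ell$ on this quotient, and let $x$ be the image of $P$. Up to sign, $u_y=\chi([y,x])\overline\chi(\ell(x)\ell(y))$, and $u'_y$ is the same with $\ell-b$ in place of $\ell$. Plancherel's formula in $\ell$ shows that $\langle u_y,u'_{y'}\rangle$ is $O(p^{-3})$ times
\[\sum_\xi\psi(b(\xi))\,\chi\Big(\frac{[\xi,y]}{[\xi,y']}\Big)\sum_{x\ne\xi}\chi\Big(\frac{[y',x]}{[y,x]}\Big).\]
This is $O(p^2)$ for $y=y'$. For $y\ne y'$ it is minus the sum of $\psi(b(\xi))$ over the complement of two lines, which is $O(p)$. Hence $\|U\|\ll1/p$. The case $w=w'$ follows by exchanging points and lines, which inverts the fraction in \eqref{u}.
\end{proof}

\subsection{The case $d\ge2$}
Put $k=\lfloor d/2\rfloor$ and $k'=d-k$. For $\tau\in M_3(O/\mf p^k)$ let $\Pi_\tau$ be the projection onto the functions with
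\[u((1+Y)g)=\chi(1+\tr\tau Y)u(g)\qquad(Y\equiv0\bmod\mf p^{k'}).\]
Let $\mathcal A$ be the scheme of matrices with characteristic polynomial $X^3$ whose upper left block has characteristic polynomial $(X-1)^2$. Its points are
\[\tau=\begin{pmatrix}1+N&\xi\\ \xi^*&-2\end{pmatrix},\qquad\tr N=\det N=0,\quad\xi^*\xi=-3,\quad\xi^*N\xi=-1 .\]
In particular $(\xi,N\xi)$ is a basis, and $H$ acts simply transitively on $\mathcal A$. The fibre over $N$ is a torsor under the centralizer of $N$. The Lie algebra $\mf z$ of this centralizer is spanned by $1-z$ and $N$. We write $\mathcal A',N',\mf z'$ for the same objects attached to $z'$.

\subsubsection*{Step 1: localization}
Differentiating \eqref{u} shows that $u_{e_1}$ transforms near $g$ according to
\[\tau=P\,(e_2^*/P_2-e_3^*/P_3)+(e_1/l_1-e_3/l_3)\,l .\]
This matrix lies in $\mathcal A$, it is regular nilpotent with flag $(P,l)$, and $Ne_1=0$. By \eqref{equi}, it follows that $\Pi_\tau u_y=0$ unless $\tau\in\mathcal A$ and $y\equiv\ker N\bmod\mf p^k$. In that case $\|\Pi_\tau u_y\|^2\ll p^{-3k}$.

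The operator $\Pi_\tau J$ factors through an eigenspace $\HH_N$ of $K_H(k')$, of dimension $\ll q_vp^{-2k}$. These spaces are orthogonal to each other. They are orthogonal to the old vectors because $N\not\equiv0\bmod\mf p$. We have $\tr J^*\Pi_\tau J\ll p^{k'-3k}$. If $d$ is odd, $J^*\Pi_\tau J$ commutes with $K_H(k)$, which acts on $\HH_N$ through a Heisenberg group. Its non-zero eigenvalues then have multiplicity at least $p$. In both cases
\begin{equation}\label{PJ}
\|\Pi_\tau J\|^2\ll p^{-2k}.
\end{equation}
Each fibre has at most $p^{2k}$ points, so (i) follows.

For $Y\in\mf z(O)$, the element $1+\varpi^kY$ fixes every $y\equiv\ker N\bmod\mf p^k$ modulo $\mf p^{3k}\subset\mf p^d$. Hence
\begin{equation}\label{eig}
1+\varpi^kY\ \text{ acts on }\ \Pi_\tau J\HH_v\ \text{ by the scalar }\ \overline\chi(\det(1+\varpi^kY)).
\end{equation}
Put $U_\tau=J^*\Pi_\tau\gamma J$. Then $U=\sum U_\tau$, summed over $\tau\in\mathcal A\cap\mathcal A'$ modulo $\mf p^k$.

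Suppose $z'\equiv z\bmod\mf p$. We claim that $U_\tau=0$ unless the lifts of $\tau$ to $\mathcal A(O)$ lie in $\mathcal A'$ modulo $\mf p^{k'}$. Let $d$ be odd and lift $N'$ to a nilpotent matrix. For $(Y,Y')=(1-z,1-z')$ or $(N,N')$, the elements $1+\varpi^kY$ and $1+\varpi^kY'$ have the same determinant and differ by an element of $K(k')$. If $U_\tau\ne0$, then \eqref{eig} for $z$ and $z'$ gives $\tr\tau(Y'-Y)\equiv0\bmod\mf p^{k'}$. These two congruences are the trace and determinant conditions defining $\mathcal A'$.

\subsubsection*{Step 2: the equations}
The conditions for $\tau\in\mathcal A$ to lie in $\mathcal A'$ are $w'(\tau+2)e'=w'(\tau^2-1)e'=0$. Define primitive pairs $(a,A)$ and $(b,B)$ by
\[\ba=a\xi+(A-a)N\xi,\qquad b=\bb N\xi,\qquad B=\bb\xi-2b .\]
Put $\sigma=Ab+aB$ and $D=Ab-aB$, so that $n=\sigma+ab$. The fibre over $N$ is parametrized by $\alpha\in O^\times$ and $\beta\in O$ through
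\[(a,A,b,B)\mapsto(\alpha a,\ \alpha(A+\beta a),\ b/\alpha,\ (B-\beta b)/\alpha).\]
This fixes $\sigma$ and $ab$, and sends $D$ to $D+2\beta ab$. Put $r_1=r+\varpi^i(a+A)$ and $s_1=s-\varpi^j(b+B)$. Multiplying out, the two conditions are unimodular linear combinations of
\[\varpi^jr_1B=\varpi^is_1A,\qquad\varpi^jr_1b-\varpi^is_1a=\varpi^{i+j}AB .\]
They imply that $r_1s_1=w'(e')$ is a unit. If $i\ne j$ and $\min(i,j)<k'$, they contradict primitivity, so $U=0$ by Step 1. If $\min(i,j)\ge k'$, then (ii) and (iii) follow from $\|U\|\ll1$.

From now on let $i=j<k'$ and $\varepsilon=\varpi^j$. Put $k_1=k$ if $j=0$, and $k_1=k'-j$ otherwise. The relevant $\tau$, which we call \emph{solutions}, satisfy
\begin{equation}\label{sys}
r_1B-s_1A\equiv0,\qquad r_1b-s_1a-\varepsilon AB\equiv0\pmod{\mf p^{k_1}}.
\end{equation}
The system is linear in $(r,s)$ with determinant $D$. It is symmetric under $(a,A,r)\leftrightarrow(b,B,-s)$. So we may assume $|r|\ge|s|$, fix $r$, and let $s$ vary. Put $m=\min(v(r),k)$, which is $0$ if $j\ge1$.

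The derivatives of \eqref{sys} with respect to $\log\alpha$ and $\beta$ are
\begin{equation}\label{jac}
(-r_1B-s_1A-\varepsilon D,\ \varepsilon D-r_1b-s_1a),\qquad(-r_1b-s_1a-\varepsilon D,\ \varepsilon D).
\end{equation}
At a solution, one of these four entries has size $\gg1$. Let $-\Delta$ be their determinant. At a solution we have, modulo $\mf p^{k_1}$,
\begin{equation}\label{ids}
\begin{gathered}
\Delta\equiv4r_1s_1ab+3\varepsilon^2(AB)^2,\qquad AB\,\Delta\equiv r_1s_1(\sigma^2+2D^2),\\
s_1D\equiv\varepsilon AB^2 .
\end{gathered}
\end{equation}
Put $W(\tau)=\min(p^{k_1},|\Delta|^{-1})$. Up to invertible changes of basis, \eqref{jac} is the matrix of the pairing $\varepsilon^{-1}\tr\tau[Y,Y']$ between $\mf z$ and $\mf z'$. So $W$ is unchanged when $z$ and $z'$ are exchanged.

In one fibre, the number of solutions modulo $\mf p^{k_1}$ with a given value of $W$ is $O(W)$. For $W<p^{k_1}$ this follows from the change of variables formula and B\'ezout's theorem. For $W=p^{k_1}$ it follows in the same way from an entry of \eqref{jac} of size $\gg1$.

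Call a solution \emph{degenerate} if $W>C_0$. Here $C_0=1$ for $v\notin S_0$, and $C_0$ is a large constant for $v\in S_0$. By \eqref{sys} and \eqref{ids}, a degenerate solution has $|AB|\gg1$.

\subsubsection*{Step 3: a majorant for $UU^*$}
Let $j\ge1$ and $c\in1+\mf p^{k_1}$. The elements $1+(c-1)z$ and $1+(c-1)z'$ act by the same scalar on $J\HH_v$ and on $\gamma J\HH_v$ respectively. Their quotient is
\[1+(c-1)(z'-z)+c^{-1}(c-1)^2z(1-z')\in K(k').\]
Inserting it and averaging over $c$ gives $U=\sum g(\tau)U_\tau$, where $g(\tau)$ is the average of the character attached to $\tau$ on this quotient. We compute
\[\tr\tau z(1-z')=-\varepsilon r(B+2b)/w'(e')-2(1-t).\]
Unless $p^j$ is bounded, a degenerate solution has $a,b\in\mf p$, so this trace has size $|\varepsilon|$. The bound for quadratic Gauss sums then gives
\begin{equation}\label{gain}
|g(\tau)|^2\ll p^{2k_1-(d-j)}=p^{2k'-d-j}\qquad(\tau\text{ degenerate}).
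\end{equation}
For bounded $p^j$ this is trivial. For $j=0$ we put $g=1$.

The vector $U_\tau^*f$ lies in the eigenspace determined by $N'$. Group the solutions by $N'$ and by $W$, and apply Cauchy--Schwarz. This gives
\begin{equation}\label{major}
UU^*\ll p^{2(k-k_1)}\sum_\tau W(\tau)|g(\tau)|^2\,U_\tau U_\tau^* .
\end{equation}
By \eqref{PJ}, $U_\tau U_\tau^*$ is $\ll p^{-4k}$ times the projection onto $\HH_N$.

We now fix $N$ and sum over $(\alpha,\beta,s)$ modulo $\mf p^{k_1}$. The non-degenerate solutions contribute $O(p^{k_1})$ to the sum of $W$. For the degenerate ones, fix $\beta$. The linear system for $(r/\alpha,s\alpha)$ has $\ll\min(|D|^{-1},p^{k_1})\ll p^j$ solutions, by \eqref{ids}. So there are $O(p^{j+m})$ pairs $(\alpha,s)$. Let $\mathcal W_N$ be the average over $\beta$ of $\min(p^{k_1},|\sigma^2+2D^2|^{-1})$, counting only those $\beta$ that occur in a degenerate solution. With $h_0=\min(j,v(n))$ we claim that
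\begin{equation}\label{W}
\mathcal W_N\ll\min(p^{k_1},p^{j+2h_0}),\qquad\text{and the mean of $\mathcal W_N$ over $N$ is }\ll p^j .
\end{equation}

This is trivial if $p^{k_1}=O(p^j)$. Otherwise $|D|\asymp|\varepsilon|$. Let $p^{-h}=\max(|a|,|b|)\asymp\max(|\sigma|,|D|)$, so that $p^h=O(p^{h_0})$. Where $|\sigma^2+2D^2|\asymp p^{-2h}$, the weight is $O(p^{2h})$, and a given $h$ occurs for a proportion $O(p^{-h})$ of all $N$. This is acceptable in both claims.

Elsewhere $|\sigma|\asymp|D|$, so $p^h\asymp p^j$. The identity $4abAB=\sigma^2-D^2$ then gives $|ab|\asymp p^{-2j}$. The derivative of $\sigma^2+2D^2$ in $\beta$ is $8abD$, of size $p^{-3j}$, and this proves the first claim. For the second, $(a,A,b,B)$ is uniformly distributed on the quadric $\sigma+ab=n$. Fix $A,B$ and use $a$ as the variable. The derivative of $\sigma^2+2D^2$ then has size $p^{-j}$. This proves \eqref{W}.

\subsubsection*{Step 4: conclusion for $j\ge1$}
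Insert \eqref{PJ} and \eqref{gain} into \eqref{major}. The resulting majorant depends only on $s\bmod\mf p^{k_1}$, that is, on the ball of radius $R=|1-t|p^{-k_1}$ containing $t$. Its sum $Q$ is diagonal, and on $\HH_N$ it is
\[\ll p^{-3k_1}(1+p^{2k'-d}\mathcal W_N)\ll\kappa^2q_v^{-2}p^{k-j}(1+\mathcal W_N).\]
Put $\varrho^2=\min(p^{k_1},p^{j+2h_0})$. By \eqref{W},
\[\|Q\|\ll\kappa^2q_v^{-2}p^{k-j}\varrho^2,\qquad\tr Q\ll\kappa^2q_v^{-1}p^k.\]
We have $|1-t|\le p^{-2j-h_0}\le\varrho^{-2}$, $Rp^k\le p^{-j-h_0}\le1/\varrho$ and $\varrho p^k\le q_v^{3/4}$. This gives (iii). The bound for $\|Q\|$ also holds when $n=0$, and it gives (ii).

\subsubsection*{Step 5: conclusion for $j=0$}
The right side of \eqref{major} depends only on $s\bmod\mf p^{k'}$. Let $Q$ be its sum over the classes that occur. We claim that
\begin{equation}\label{Q0}
\|Q\|\ll q_v^{-2}p^{k'+m}.
\end{equation}
If $d$ is even or $v\in S_0$, this follows from Step 3.

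Otherwise we must gain a factor $p^{-2}$ when we average $U_\tau U^*_\tau$ over the $p$ lifts of $s\bmod\mf p^k$. By \eqref{PJ} and \eqref{eig},
\[U_\tau U_\tau^*\ll p^{-2k}J^*\Pi_\tau\Pi'\Pi_\tau J,\]
where $\Pi'$ projects onto one of the $p^2$ eigenspaces of $1+\varpi^k\mf z'$ in the range of $\Pi_\tau$. Changing the lift of $s$ conjugates $\Pi'$ by an element $1+\varpi^kY$. This shifts the eigencharacter by $Y'\mapsto\tr\tau[Y,Y']$. By \eqref{eig} we may also conjugate by $1+\varpi^k\mf z$ without changing the majorant. So the average of $\Pi'$ is $p^{-2}$ times the identity, provided that \eqref{sys} has rank two modulo $\mf p$ in the variables $(\alpha,\beta,s)$.

The rank is two if $\Delta$ is a unit. Otherwise $D$ is a unit. If $r$ is a unit, the directions $\alpha,s$ span the directions $r,s$, and the rank is two. If $r\equiv s\equiv0$, the derivatives in $\beta$ and $s$ are $D(-2,1)$ and $-(A,a)$. They are independent, since $A\equiv-2a$ in \eqref{sys} would force $b\equiv B\equiv0$. This proves \eqref{Q0}, and hence (ii).

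The equation $w'(\tau+2)e'=0$ gives $\bb N\ba\equiv-3n\bmod\mf p^m$, and $n$ is a unit if $m>0$. So only a proportion $O(p^{-m})$ of the $N$ occur, and $\tr Q\ll q_v^{-1}p^{k'}$. Take $R=|1-t|p^{-k'-m}$ and $\varrho^2=\max(1,p^{k'+m}q_v^{-4/5})$. Since $k'+k/3\le4d/5$, we have $\varrho^3\le p^m$. This gives (iii) and completes the proof of Proposition \ref{local}.\qed

\section{The Eisenstein series and its toric periods}\label{sec:eis}

Let $\HH=\bigotimes_{v\in S}\HH_v$, and write $J$ and $U$ for the tensor products of the local operators. For $y\in\PP^1(F_S)$ let $[y]\in\HH$ be its basis vector, projected at each active place onto the orthogonal complement of the old vectors. By Proposition \ref{local}(i), $J[y]=u_y$.

Let $q^{3/10}\ll X\lle q^{1/2}$, let $V_1\in C_c^\infty(\mathbb R_{>0})$ and let $\eta\in C^\infty(\PP^1(F_\infty))$. Our bounds depend only on the supports and on finitely many derivatives of such weights. Put
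\[E(x)=\frac1X\sum_{y\in\PP^1(F)}V_1\Big(\frac{h(y;x)}X\Big)\eta(x_\infty^{-1}y)\,[x_S^{-1}y],\qquad x\in H(\A).\]
This function is invariant under $H(F)$ and under the centre of $H(\A)$. By Lemma \ref{height} the sum has $O(X^2)$ terms. By the same lemma applied to a sublattice, $O(1+X^2/q)$ of them lie in each residue class. Hence
\begin{equation}\label{sup}
\|E(x)\|\lle1,\qquad\text{and}\qquad E(x)=0\ \text{ unless }\ \min_yh(y;x)\gg1/X .
\end{equation}
The same holds for the archimedean derivatives of $E$. Define
\[E_\nu(x)=\int_{T(F)\backslash T(\A)}E(cx)\nu(c)\,d^\times c .\]
Let $n_v(x)\le1$ be the chordal distance between $x_v^{-1}e_1$ and $x_v^{-1}e_2$. At finite $v$ it determines the class of $x_v$ modulo the diagonal torus on the left and $K_H$ on the right. At the finite places outside $S$, these numbers are the absolute values of an integral ideal $\mf n(x)$.

\begin{proposition}\label{toric}
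The vector $E_\nu(x)$ vanishes unless $C(\nu_v)\le q_v/n_v$ at every finite place, where $q_v=1$ outside $S$. It is negligible unless $C(\nu_v)\lle1/n_v$ at every archimedean place.

Let $\delta_v\gg1$ for $v\in S\cup S_\infty$, and put $\delta=\prod\delta_v$. For each ideal $\mf n$ prime to $S$ with $\Nm\mf n\ll L^2/\delta$, let $x_{\mf n}$ satisfy $\mf n(x_{\mf n})\mid\mf n$ and $n_v(x_{\mf n})\gg1/\delta_v$. Then
\[\sum_{\mf n}\Nm(\mf n(x_{\mf n}))^{3/2}\int\|E_\nu(x_{\mf n})\|^3\,d\nu\lle(L^2/\delta)^{3/2}.\]
\end{proposition}

\begin{proof}
The matrix $x_v^{-1}cx_v-1$ has size $|c-1|/n_v$. This gives the first two statements, by invariance and by integration by parts.

Write $V_1(r)=\int\widetilde V_1(s)r^{-2s}ds$ and unfold. The open $T(F)$-orbit on $\PP^1(F)$ contributes $\int\widetilde V_1(s)X^{2s-1}\bigotimes_v\theta_v\,ds$, for $\re s>1$. Use the local variable $y=x_v^{-1}c^{-1}(e_1+e_2)\in\PP^1(F_v)$, and let $d_1,d_2$ be its distances to $x_v^{-1}e_1$ and $x_v^{-1}e_2$. Up to a factor $\asymp1$,
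\[\theta_v=\int_{\PP^1(F_v)}(d_1d_2/n_v)^{s-1}\nu_v(c)\,\eta_v(y)\,dy ,\]
where $\eta_v(y)$ is $[y]$ on $S$ and $1$ at the other finite places. At infinity we integrate jointly against $\eta$. At a finite place outside $S$ with $n_v=1$, the integral is $L_v(\nu,s)L_v(\overline\nu,s)/\zeta_v(2s)$ up to a factor of modulus one.

Suppose first that $\nu$ is not of the form $|\cdot|^{i\tau}$. The two closed orbits contribute nothing, and we can move to $\re s=\frac12+\epsilon$. There the integrand has $L^1$-norm $\ll n_v^{1/2-\epsilon}$ and $L^2$-norm $\ll n_v^{-2\epsilon}$. For $v\in S$ we claim that
\[\|\theta_v\|^2\ll n_v^{-4\epsilon}/\max(q_v,C(\nu_v)).\]
Before projection, the coordinates of $\theta_v$ are integrals over balls of radius $1/q_v$. The bound with $q_v$ follows from the $L^2$-norm. On a ball that contains neither point $x_v^{-1}e_i$, the distances $d_i$ are constant, and $c$ runs over a coset of the group $|c-1|\le n_v/(q_vd_1d_2)$. So the coordinate vanishes unless $d_1d_2/n_v\ge C(\nu_v)/q_v$, and these balls contribute $\ll n_v^{-2\epsilon}/C(\nu_v)$. Each of the remaining balls, at most two, is stable under the units with $|c-1|\le n_v$. Its coordinate vanishes unless $C(\nu_v)\le1/n_v$, and then the $L^1$-bound suffices. This proves the claim.

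Put $C=\prod_S\max(q_v,C(\nu_v))\prod_{S_\infty}C(\nu_v)$. Up to a negligible error, we have shown that
\[\Nm(\mf n(x))^{1/2}\|E_\nu(x)\|\lle C^{-1/2}\int_{(1/2+\epsilon)}|\widetilde V_1(s)L^S(\nu,s)L^S(\overline\nu,s)|\,|ds| .\]
Let $M_0=L^2/\delta$. Split the $\nu$ dyadically by the $C(\nu_v)$ and by the norm $M\ll M_0$ of the conductor away from $S$. Each $\nu$ occurs for $O(M_0/M)$ ideals $\mf n$. By Lemma \ref{sixth} and $C\gg q\gg M_0$, each piece contributes
\[\lle(M_0/M)\,C^{-3/2}\big(CM^2+(CM)^{3/2}\big)\ll M_0^{3/2}.\]

If $\nu=|\cdot|^{i\tau}$, we stay on $\re s=1+\epsilon$. The integrand is then $O(n_v^{-\epsilon})$ and depends only on $d_1,d_2$. So for $v\in S$ the vector of integrals over balls differs from an old vector in at most two coordinates, and $\|\theta_v\|\ll n_v^{-\epsilon}/q_v$. The open orbit contributes $\lle X/q\lle1/X$, and the closed orbits contribute $O(1/X)$. We may assume $|\tau|\lle\delta$. These characters therefore give $\lle M_0^{5/2}\delta X^{-3}\ll M_0^{3/2}$, because $X^3\gg L^2$.
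\end{proof}

\section{Approximate functional equation: choice of test vector}\label{sec:afe}

\subsection{Approximate functional equation}
Let $\widehat\Phi(s)=\int\Phi(y)|y|^sd^\times y$. For $V\in C_c^\infty(\mathbb R_{>0})$ write $V(r)=\int\widehat V(s)r^sds$. The conductor of $\pi\otimes\chi$ is $O(q^3)$. Apply \cite[Theorem 5.3]{IK} with the test function $e^{s^2}\widehat\Phi(s)\widehat\Phi(-s)$. Keep one factor $\widehat\Phi(s)$, and partition dyadically the inverse Mellin transform of the remaining factors, including the Euler factors at $S$. Up to a negligible error, $L(\pi\otimes\chi,\frac12)\lle\sup|\Sigma(M)|$, where
\[\Sigma(M)=\int_{(1)}L^S(\pi\otimes\chi,\tfrac12+s)\widehat\Phi(s)\widehat V(s)M^s\,ds ,\]
$M\lle q^{3/2}$, and $V$ runs over a bounded subset of $C_c^\infty(\mathbb R_{>0})$. Put
\[\mathcal D(s_1,s_2)=\widehat\Phi(s_1)\widehat\Phi(s_2)\frac{L^S(\pi\otimes\chi,\frac12+s_1)L^S(\tilde\pi\otimes\overline\chi,\frac12+s_2)}{\zeta^S(1+s_1+s_2)},\]
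\[I(M)=\iint\mathcal D(s_1,s_2)\widehat V(s_1)\widehat{\overline V}(s_2)M^{s_1+s_2}ds_1ds_2 .\]
Then $|\Sigma(M)|^2\le\sum_{\mf a}\Nm\mf a^{-1}|I(M/\Nm\mf a)|$. The integral $I(M)$ vanishes for small $M$, and $I(M)\lle M$ by absolute convergence. So Theorem \ref{main} follows from the bound
\begin{equation}\label{goal}
I(M)\lle q^{13/10}\qquad\text{for }\ q^{13/10}\le M\lle q^{3/2}.
\end{equation}

\subsection{The test vector}
Define the local integrals
\[Z_v(\varphi)=\iint W_\varphi(\diag(y_1,y_2,1))\chi_v(y_1y_2)|y_1|^{s_1-1/2}|y_2|^{1/2-s_2}\,d^\times y_1d^\times y_2 .\]
The product of $Z_v(\varphi_v^\circ)$ over all $v\notin S$ is $\mathcal D(s_1,s_2)$. At the finite places this is Bump's double Dirichlet series \cite{Bu}.

For $v\in S$ let $\varphi_v$ be the average of $\pi(\diag(\varpi^{a_v},\varpi^{-a_v},1))\varphi_v^\circ$ over $u_{12}(\mf p^{a_v+c_v})$. It equals the average of the same vector over $K(a_v+c_v)$. Hence it is fixed by $B^-\cap K(c_v)$.

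\begin{lemma}\label{test}
We have $\|\varphi_v\|^2\ll q_v^{-1}\|\varphi_v^\circ\|^2$. Moreover
\[Z_v(\pi(u_{e_1})\varphi_v)=\varepsilon_v\,(p^{a_v}\Nm\mf d_v)^{s_1+s_2},\qquad|\varepsilon_v|\asymp q_v^{-2},\]
where $\varepsilon_v$ does not depend on $s_1,s_2$.
\end{lemma}

\begin{proof}
The norm of $\varphi_v$ equals the norm of the average of $\varphi_v^\circ$ over $u_{12}(\mf p^{c_v-a_v})$. In the Kirillov model, this averaging restricts to the matrices in $\GL_2$ whose lower left entry is $O(1/q_v)$. For $v\in S_0$ the first claim follows from compact support. For $v\notin S_0$, Shintani's formula bounds the ratio of the squared norms by
\[q_v^{-1}\sum_{i,j\ge0}(i+j+1)^6p^{(2\vartheta-1)(i+j)}\ll q_v^{-1}.\]

The functional $Z_v$ transforms under $B_H(O)$ by $\overline\chi\circ\det$. So
\[Z_v(\pi(u_{e_1})\varphi_v)=\pm\operatorname{vol}(\Omega)Z_v(\pi(n_1)\varphi_v).\]
The Whittaker function in the last integral is $\psi(y_1+1/y_2)W^\circ_v(\diag(\varpi^{a_v}y_1,\varpi^{-a_v}y_2,1))$. Only $|y_1|=|y_2|^{-1}=p^{a_v}\Nm\mf d_v$ contributes, and it gives two Gauss sums of size $\asymp q_v^{-1/2}$.
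\end{proof}

\section{Amplification}\label{sec:amp}

Let $\mf l,\mf l'$ run over the primes outside $S$ with norm in $[L,2L]$. We have
\begin{equation}\label{pnt}
\sum_{\mf l}|\lambda(\mf l)|^2\asymp L/\log L .
\end{equation}
This is the prime number theorem for $L(\pi\times\tilde\pi,s)$, which follows from its non-vanishing on $\re s=1$ \cite{Sha}. Higher prime powers and the primes in $S$ are negligible in it, because on $\GL_3$ the Satake parameters are $\ll\min(1+|\lambda(\mf p)|,p^\vartheta)$.

Let $f_{\mf l}=\bigotimes_{v\notin S}f_v$ transform under the centre by $\omega^{-1}$, with the following components.
\begin{itemize}
\item $f_\infty$ is smooth and supported, modulo the centre, in a small fixed neighbourhood of $1$.
\item At finite $v\ne\mf l$, $f_v$ is the indicator of $K$, extended by the centre.
\item At $v=\mf l$, $f_v$ is the indicator of the $g$ with $gO^3=O^3+\varpi^{-1}O(\mathbf c,1)$ for some primitive $\mathbf c\in O^2$, extended by the centre.
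\end{itemize}
Let $V_2\in C_c^\infty(\mathbb R_{>0})$. For $g\in G(\A)$ with $g_S=x_Sk$, where $x_S\in H(F_S)$ and $k\in K_S$, put
\[\Psi_{\mf l}(g)=\int_{H(\A^S)}\chi(\det x)V_2(|\det x|)\,(JE(x))(k)\,f_{\mf l}((x^S)^{-1}g^S)\,dx^S .\]
This is well defined by \eqref{equi}. Extend it by $\omega^{-1}$ on the centre and by zero elsewhere. Put
\[\Psi(g)=\sum_{\mf l}\lambda(\mf l)\sum_{\gamma\in G(F)/Z(F)H(F)}\Psi_{\mf l}(\gamma^{-1}g).\]
By \eqref{sup}, $\Psi$ has compact support on $Z(\A)G(F)\backslash G(\A)$.

\begin{proposition}\label{norm}
We have $\|\Psi\|^2\lle L^3$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}, assuming Proposition \ref{norm}]
Let $\varphi\in\pi$ have components $\varphi_v$ on $S$, spherical components at the other finite places, and a fixed smooth component $\varphi_\infty$. The constant term of a cusp form along $u_{12}$ is $\sum_{y_1,y_2\in F^\times}W(\diag(y_1,y_2,1)g)$. Unfolding $\Psi$, then $E$, then this sum, we find that $\int\varphi\Psi$ is a constant multiple of
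\[\sum_{\mf l}\frac{\lambda(\mf l)}X\iint W_{\mf l}(\diag(y_1,y_2,1))\chi(y_1y_2)V_1\Big(\frac{|y_2/y_1|^{1/2}}X\Big)V_2(|y_1y_2|)\Big|\frac{y_2}{y_1}\Big|\,d^\times y_1d^\times y_2 .\]
Here $W_{\mf l}$ is the Whittaker function of $\pi(\eta')\pi(u_{e_1})\pi(f_{\mf l})\varphi$, where $\eta'(k)=\chi(\det k)\eta(k^{-1}e_1)$ on the maximal compact subgroup of $H(F_\infty)$.

By the Dixmier--Malliavin theorem \cite{DM}, applied twice, $\varphi^\circ_\infty$ is a finite sum of vectors $\pi(\eta')\pi(f_\infty)\varphi_\infty$, with $\eta'$ smooth and $f_\infty$ of arbitrarily small support. Averaging $\eta'$ over the compact diagonal torus against $\chi$ puts it in the form above and does not change the integral.

Put $X=M/\prod_Sp^{a_v}\Nm\mf d_v\asymp M/q$. By Fourier expansion, $X|y_1/y_2|^{1/2}V(X|y_1|)\overline V(X/|y_2|)$ is a rapidly convergent sum of products $V_1V_2$ as above.

The component of $f_{\mf l}$ at $\mf l$ is the Hecke operator with eigenvalue $\Nm\mf l\,\overline{\lambda(\mf l)}$, with $\Nm\mf l+2$ cosets removed. These cosets have representatives in $ZB_H$, under which $Z_{\mf l}$ is equivariant. So on $\re s_i=\epsilon$, this component multiplies $Z_{\mf l}(\varphi^\circ_{\mf l})$ by $\Nm\mf l\,\overline{\lambda(\mf l)}+O(L^{1/2+\epsilon})$. We estimate the error with the convexity bound for $\mathcal D$.

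Lemma \ref{test} gives $\|\varphi\|\lle q^{-1/2}$. Combining it with \eqref{pnt}, Cauchy--Schwarz and Proposition \ref{norm}, we obtain
\[q^{-2}L^2|I(M)|\lle q^{-1/2}L^{3/2}+q^{-2}\,q^{3/2}L^{3/2}.\]
Hence $I(M)\lle q^{3/2}L^{-1/2}=q^{13/10}$, which is \eqref{goal}.
\end{proof}

\subsection{The geometric expansion}
Unfolding one factor gives
\begin{equation}\label{geo}
\|\Psi\|^2=\sum_{\mf l,\mf l'}\lambda(\mf l)\overline{\lambda(\mf l')}\int_{Z(\A)H(F)\backslash G(\A)}\sum_{z'=\gamma z\gamma^{-1}}\Psi_{\mf l}(g)\overline{\Psi_{\mf l'}(\gamma^{-1}g)}\,dg .
\end{equation}
Let $x$ and $x'$ be the $H$-variables of the two factors. The integral over $K_S$ is $\langle E(x),UE(x')\rangle$, where $U$ is attached to the idempotent $x_S^{-1}z'x_S$. At infinity, $g^{-1}zg$ and $g^{-1}z'g$ are both close to $z$. So $t=t(z')$ is close to $1$ there, and in particular $t\ne0$. We call a term \emph{singular} if $t=1$ and \emph{regular} otherwise.

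At each finite place let $\Lambda=g_vO^3$, and scale $e,e',w,w'$ to be primitive in $\Lambda$ or its dual. Then $w(e)$ and $w'(e')$ generate $\mf l$ and $\mf l'$. Let $\mf x$ and $\mf y$ be the integral ideals generated by $w'(e)$ and $w(e')$. We have
\begin{equation}\label{xy}
\mf x\mf y=t\,\mf l\mf l',\qquad\Nm\mf x\asymp\Nm\mf y\asymp L .
\end{equation}
To see the second claim, normalize $|\det g|=1$. Since $|\det x|\asymp|\det x'|\asymp1$, the vectors $g^{-1}e,g^{-1}e'$ have ad\`elic norm $\asymp L^{1/3}$, and $wg,w'g$ have ad\`elic norm $\asymp L^{2/3}$. Now apply the product formula to $w'(e)$ and $w(e')$.

\section{Bounds for the singular terms}\label{sec:sing}

If $t=1$, then $z'$ is given by $(\ba,1)$ and $(\bb,1)$, with $\ba,\bb$ rational and $\bb\ba=0$. By \eqref{xy}, $\{\mf x,\mf y\}=\{\mf l,\mf l'\}$. Fix $x\in H(F)\backslash H(\A)$ and measure $\ba,\bb$ in the frame $x$. They are bounded at infinity, and $\mf y\ba$ and $\mf x\bb$ are integral. We count the choices of $\mathbf c\bmod\mf l$, that is, of $\Lambda$.
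\begin{itemize}
\item If $\mf y=\mf l$, then $(\ba,1)\in\Lambda$, so $\ba$ is integral. The integrality of $w'$ on $\varpi^{-1}(\mathbf c,1)$ leaves $O(L)$ choices. The only exception is when $\mf l=\mf l'$ and $\bb$ is integral, and then there are $O(L^2)$ choices.
\item If $\mf y=\mf l'\ne\mf l$, then $\varpi^{-1}(\ba,1)\in\Lambda$ at $\mf l$, and this determines $\Lambda$.
\end{itemize}
So we must count pairs with $\mf a\ba$ and $\mf b\bb$ integral, with weight $L^2\|U\|/\Nm(\mf a\mf b)$. Here $(\mf a,\mf b)$ is $(1,\mf l')$, $(\mf l',\mf l)$ or $(1,1)$. By \eqref{sup}, the factors $E$ cost $\lle1$.

Let $\mf i,\mf j$ be the $S$-parts of the contents of $\ba,\bb$. There are $\lle1$ possibilities for them. A line $y$ contains $O(\Nm(\mf a/\mf i)/h(y;x))$ admissible $\ba\ne0$, and $O(\Nm(\mf b/\mf j)/h(y;x))$ admissible $\bb\ne0$ vanish on it. Only heights $1/X\ll h(y;x)\ll L$ occur. We sum dyadically over the height, integrate over $x$ by Lemma \ref{height}, and apply Proposition \ref{local}(ii). For each pair $\mf l,\mf l'$ we find the following.
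\begin{itemize}
\item If $\ba,\bb\ne0$, the mean count is $\lle\Nm(\mf a\mf b)/\Nm(\mf i\mf j)$, and $\|U\|\lle\Nm(\mf i\mf j)q^{-1/2}$. These terms give $\lle L^2q^{-1/2}$.
\item If $\ba=0$ and $\bb\ne0$, the mean count is $\ll\Nm(\mf b/\mf j)^2$, and $\|U\|\lle\Nm\mf j^2/q$. These terms give $\lle L^3/q$, and so do those with $\ba\ne0$ and $\bb=0$.
\item If $\ba=\bb=0$, then $z'=z$ and $\mf l=\mf l'$. This term gives $\lle L^2$.
\end{itemize}
By \eqref{pnt}, the singular terms of \eqref{geo} contribute
\[\lle L^4q^{-1/2}+L^5q^{-1}+L^3\ll L^3 .\]

\section{Bounds for the regular terms}\label{sec:reg}

For each $t\ne0,1$ the idempotents $z'$ form one $H(F)$-orbit, with stabilizer $T(F)$. It is represented by
\[\gamma_t=\begin{pmatrix}1&0&0\\0&1&1\\0&1-1/t&1\end{pmatrix}.\]
Its contribution to \eqref{geo} is an integral over $Z(\A)T(F)\backslash G(\A)$. We integrate first over $T(F)\backslash T(\A)$, which replaces $(x,x')$ by $(cx,cx')$.

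\subsection{The local orbits}
Let $v$ be finite. The matrix of pairings between $e,e'$ and $w,w'$ has determinant $\mf m=(1-t)\mf l\mf l'$. Its entries are coprime. Otherwise $1-t$ would be a non-zero algebraic integer that is small at every archimedean place.

Let $V_0=\langle e,e'\rangle$, and let $\mathrm{pr}$ be the projection onto $V_0$ along $e_1$. We have a chain
\[Oe+Oe'\ \subset\ \Lambda\cap V_0\ \subset\ \mathrm{pr}\,\Lambda\ \subset\ \{y\in V_0:w(y),w'(y)\in O\}\]
with cyclic total quotient $O/\mf m$. Let $\mf p^i,\mf n_0,\mf p^j$ be the three indices. Together with $v(\mf x)$, they determine the chain up to scaling. The remaining data in $\Lambda$ are its intersection with $F_ve_1$ and a gluing isomorphism modulo $\mf n_0$. The group $T(F_v)$ acts transitively on these data. So we obtain one orbit, of mass at most $\Nm\mf n_0$. We have $n_v(x)\ge|\mf n_0|_v$. If $v\nmid\mf l\mf l'$, equality holds, and $i,j$ are the invariants of $x_v^{-1}z'x_v$ from Section \ref{sec:loc}.

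The upper left block of $\gamma_t$ is the identity. So, up to scaling, $x_vO^2$ and $x'_vO^2$ are the images of $\Lambda\cap\ker w$ and $\Lambda\cap\ker w'$ in $\Lambda/Oe$. They have indices $\mf l$ and $\mf x$ there. Call a term \emph{generic} if $\mf m$ is prime to $\mf l\mf l'$; it is then prime to $\mf x$ as well. For a generic term the two images coincide if $v\mid\mf m$. If $v\nmid\mf m$, both are diagonal lattices with the same first summand. Hence, modulo the centre and $K_H$,
\begin{equation}\label{shift}
x'_v=\diag(\mf l/\mf x,1)\,x_v\qquad\text{for generic terms.}
\end{equation}

At an archimedean place, $x_v^{-1}x_v'$ lies in a fixed compact set. Moreover $\|x_v^{-1}e_2\|\ll1$ and $\|e_2^*x_v\|\ll|1-t|_v^{-1}$. These conditions define a set of volume $\ll|1-t|_v^{-1}$ in $T(F_v)\backslash H(F_v)$, on which $n_v(x)\gg|1-t|_v$.

We now fix $i,j,\mf n_0,v(\mf x),v(\mf y)$ at all $v\in S$. We also fix numbers $\delta_v\asymp|1-t|_v^{-1}$ for $v\in S\cup S_\infty$, with equality on $S$. There are $\lle1$ choices. We can then take $x_S$ independent of $t$, and $x_v^{-1}z'x_v$ runs in a family. For generic terms we can take $x'_S$ independent of $t$ too, by \eqref{shift}. Let $\delta,\kappa,\varrho$ be the products of the local quantities. Let $\mf n$ be the part of $\mf m$ prime to $S$, so that
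\[\Nm\mf n\asymp L^2/\delta .\]
We take the supremum over $x_\infty,x_\infty'$. The places in $S\cup S_\infty$ then contribute a mass $\lle\delta/\kappa$. We write $U_t$ for the operator at $S$.

\begin{lemma}\label{avg}
For fixed $\mf n$, summing over all $t$ that occur for some $\mf l,\mf l'$,
\begin{equation}\label{op}
\Big\|\sum_tU_tU_t^*\Big\|\lle L^2\varrho^2\kappa^2q^{-2}.
\end{equation}
For fixed $\mf l,\mf l'$,
\begin{equation}\label{hs}
\sum_t\tr U_tU_t^*\lle L^2\varrho^{-1}\kappa^2q^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
For fixed $\mf n$, the elements $1/(1-t)\in\mf m^{-1}$ lie in an ad\`elic box of volume $\asymp L^2$. So the number of $t$ in a product of balls of radii $R_v$ is
\[\ll1+L^2\prod_S\frac{R_v}{|1-t|_v}\ll L^2\prod_S\max\Big(\frac{R_v}{|1-t|_v},q_v^{-4/5}\Big),\]
since $L^2=q^{4/5}$. For fixed $\mf l,\mf l'$, the elements $t\in(\mf l\mf l')^{-1}$ lie in a box of volume $\asymp L^2$. Their number in such a product is $\ll L^2\prod_S\max(R_v,q_v^{-4/5})$. Now take the tensor product of the bounds in Proposition \ref{local}(iii).
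\end{proof}

Note that $\mf n$ and $t$ determine $\{\mf l,\mf l'\}$, and that they leave $\lle1$ choices for the remaining data.

\subsection{The non-generic terms}
Each orbit has total mass $\lle L^2/\kappa$. By \eqref{sup}, its contribution is $\lle|\lambda(\mf l)\lambda(\mf l')|\int\|U_t^*E(cx)\|\,d^\times c$, and the integrand is supported on a set of volume $\lle1$. Outside $S\cup S_\infty$, the integral depends on $x$ only through the divisor $\mf n(x)$ of $\mf n$.

For fixed $\mf l,\mf l'$, a non-generic $t$ is a non-zero element of $\mf l^{-1}$ or of $\mf l'^{-1}$. So there are $O(L|t|_S)$ of them, where $|t|_S=\prod_S|t|_v$. By Cauchy--Schwarz, \eqref{pnt} and \eqref{op}, the total is
\[\lle\frac{L^2}\kappa\,\big(L^3|t|_S\big)^{1/2}\Big(\frac{L^2}\delta\cdot\frac{L^2\varrho^2\kappa^2}{q^2}\Big)^{1/2}\ll\frac{L^{11/2}}q=L^3 .\]
Here we used $\varrho^2|t|_S\ll\delta$.

\subsection{The generic terms}
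We keep the condition $\Nm\mf x\asymp L$, separate the two factors $V_2$ by Mellin inversion, and apply Plancherel's formula on $T(F)\backslash T(\A)$. For each $\mf n$ we fix the three indices at the places dividing it, at a cost $\lle1$. By \eqref{shift}, it suffices to bound
\begin{equation}\label{reg}
\frac\delta\kappa\sum_{\mf n}\Nm(\mf n(x_{\mf n}))\int\|E_\nu(x_{\mf n})\|\,\|E_{\nu|\cdot|^{i\tau}}(x'_{\mf n})\|\,\|\mathcal Z_{\mf n}(\nu)\|\,d\nu
\end{equation}
uniformly in $\tau\in\mathbb R$. Here $x_{\mf n}$ and $x'_{\mf n}$ agree outside $S\cup S_\infty$ and satisfy the hypotheses of Proposition \ref{toric}. The last factor is
\[\mathcal Z_{\mf n}(\nu)=\sum_{\iota=(\mf l,\mf l',t,\mf x)}b_\iota\,\nu(\mf x^S/\mf l)\,P_\nu U_t,\qquad b_\iota\ll|\lambda(\mf l)\lambda(\mf l')|,\]
where $b_\iota$ does not depend on $\nu$, and $\mf x^S$ is the part of $\mf x$ prime to $S$. To define $P_\nu$, let $\mathcal T$ be the group of $c\in\prod_SO_v^\times$ with $|c-1|_v\le1/\delta_v$. It acts on $\HH$ through $x_S^{-1}cx_S$, and $P_\nu$ is the projection onto the eigenspace, determined by $\nu|_{\mathcal T}$, that contains $E_\nu(x_{\mf n})$.

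By Proposition \ref{toric} we may restrict $\nu$ to a set $\mathcal F_{\mf n}$. It consists of the characters whose conductor away from $S$ divides $\mf n$, with $C(\nu_v)\le q_v\delta_v$ on $S$ and $C(\nu_v)\lle\delta_v$ on $S_\infty$. By Cauchy--Schwarz, \eqref{pnt} and \eqref{op},
\begin{equation}\label{Zsup}
\|\mathcal Z_{\mf n}(\nu)\|\lle L^2\varrho\kappa/q .
\end{equation}

\begin{lemma}\label{pars}
We have $\displaystyle\sum_{\mf n}\int_{\mathcal F_{\mf n}}\|\mathcal Z_{\mf n}(\nu)\|^2d\nu\lle L^6\kappa^2/(\varrho q)$.
\end{lemma}

\begin{proof}
We bound the operator norm by the Hilbert--Schmidt norm. We majorize the indicator of $\mathcal F_{\mf n}$ by a constant times the non-negative Fourier transform of a probability density on $\A^\times$. We take this density uniform on the corresponding unit groups at the finite places, and supported in $|c-1|_v\ll1/\delta_v$ at infinity.

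Open the square, write $P_\nu$ as an average over $\mathcal T$, and apply Poisson summation for $F^\times\subset\A^\times$. After averaging over $\mathcal T$, the density is $\lle\delta\,\Nm\mf n\asymp L^2$. So, for fixed $\mf n$, the integral is
\[\lle L^2\sum_{\iota_1,\iota_2}|b_{\iota_1}b_{\iota_2}|\,\|U_{t_1}\|_{\mathrm{HS}}\|U_{t_2}\|_{\mathrm{HS}}\,\#\Xi(\iota_1,\iota_2).\]
Here $\Xi(\iota_1,\iota_2)$ is the set of generators $\xi\in F^\times$ of $\mf x_2\mf l_1/(\mf x_1\mf l_2)$ with $\xi\equiv1\bmod\mf m$ and $|\xi-1|_v\ll1/\delta_v$ at infinity.

We claim that for fixed $\iota_1$ there are $O(1)$ pairs $(\iota_2,\xi)$. Define an ad\`elic norm on pairs $(y_1,y_2)$ by
\[\begin{cases}\max(|y_2|_v,\ |y_1-y_2|_v/|1-t_1|_v)&\text{if $v\mid\mf m$ or $v\in S_\infty$},\\
\max(|y_2|_v,\ |y_1|_v|\mf x_1/\mf l_1|_v)&\text{otherwise.}\end{cases}\]
By \eqref{xy} its covolume is $\asymp L^2$. The vector $(\xi,1)$ has norm $\ll\Nm\mf l_2\ll L$. So the point $(\xi:1)$ has bounded height, and Lemma \ref{height} leaves $O(1)$ values of $\xi$.

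Each $\xi$ determines the coprime ideals $\mf x_2$ and $\mf l_2$. The element $1/(1-t_2)$ lies in $\mf l_2\mf m^{-1}$ and in $1+\mf x_2\mf m^{-1}$, hence in a single coset of $\mf l_2\mf x_2\mf m^{-1}$. It has size $\asymp\delta_v$ at infinity. This is a box of volume $O(1)$. So there are $O(1)$ values of $t_2$, and each determines $\mf l_2'$. The claim follows.

By symmetry in $\iota_1,\iota_2$, the integral is $\lle L^2\sum_\iota|b_\iota|^2\tr U_tU_t^*$. Summing over $\mf n$ and applying \eqref{hs} and \eqref{pnt} proves the lemma.
\end{proof}

\subsection{Conclusion}
By \eqref{Zsup} and Lemma \ref{pars},
\[\sum_{\mf n}\int_{\mathcal F_{\mf n}}\|\mathcal Z_{\mf n}(\nu)\|^3\,d\nu\lle L^8\kappa^3q^{-2}.\]
H\"older's inequality and Proposition \ref{toric} now bound \eqref{reg} by
\[\lle\frac\delta\kappa\cdot\frac{L^2}\delta\cdot\kappa L^{8/3}q^{-2/3}=L^{14/3}q^{-2/3}=L^3 .\]
Together with the bounds for the singular and the non-generic terms, this proves Proposition \ref{norm}, and hence Theorem \ref{main}.\qed

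\end{document}
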